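\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\title[Crossed product decompositions]{Crossed Product Decompositions and
Superrigidity of Twisted Bernoulli Shift Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tb}{\widetilde{\beta}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

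\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study the $\mathrm{II}_1$ factors associated with Sako's twisted Bernoulli
shift actions $\beta(H,\mu,\chi)$ of $\Z^2\rtimes\mathrm{SL}(2,\Z)$. We
determine all their decompositions as the crossed product of an arbitrary
finite von Neumann algebra by an ICC group. For all triplets $(H,\mu,\chi)$,
conjugacy of the actions is equivalent to stable isomorphism of the crossed
products. The action is determined by its crossed product, among all trace
preserving actions of the group, if and only if $\Hom(H,\Z)=0$. This gives
continuously many superrigid actions on the AFD $\mathrm{II}_1$ factor.
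\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much of a twisted Bernoulli shift action can be recovered
from its crossed product. These actions of
$\Gamma=\Z^2\rtimes\mathrm{SL}(2,\Z)$ were introduced by Sako \cite{Sa}. One
action $\beta=\beta(H,\mu,\chi)$ is attached to each countable abelian group
$H\ne\{0\}$ with a $2$-cocycle $\mu$ and a character $\chi$. Sako classified
them up to conjugacy. On the AFD $\mathrm{II}_1$ factor he also deduced
conjugacy from outer conjugacy, assuming that the base algebra is
equivariantly malleable and that the second action is ergodic on $\Z^2$.

The crossed product $M$ of $\beta$ is a twisted group von Neumann algebra of a
group $\cG=\Lambda(H)\rtimes\Gamma$. Two obstacles arise when we compare it
with an unknown decomposition $M=B\rtimes G$. The algebra $B$ need not be
abelian or even amenable, so arguments about Cartan subalgebras are not
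available. Moreover, $\cG$ has many normal subgroups, so the decomposition is
far from unique. Our main result, Theorem \ref{main}, says that for ICC groups
$G$ these normal subgroups account for everything. Every such decomposition
comes from a homomorphism $q\colon\cG\to G$, up to induction from a subgroup of
finite index. If $B$ is a factor, then $q$ is onto and $B$ is unitarily
conjugate to the algebra of $\ker q$. No assumption is made on $(H,\mu,\chi)$
or on $B$.

On the way we remove both assumptions from Sako's outer conjugacy theorem
(Theorem \ref{cocycle}). We show that his conjugacy invariants classify the
factors $M$ up to stable isomorphism, and we compute $\Out(M)$ (Section
\ref{iso}). In Section \ref{examples} we prove that $\beta$ is the only trace
preserving $\Gamma$-action with crossed product $M$ if and only if
$\Hom(H,\Z)=0$. We also show that $\cG$ is determined by its group von Neumann
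algebra, for every $H$.

The deformation argument of Section \ref{malleability} follows Popa
\cite{Po1,Po2}. Popa and Vaes \cite{PV1} classified quotients of generalized
Bernoulli actions by compact groups up to orbit equivalence. They also proved
rigidity for isomorphisms between two generalized Bernoulli crossed products,
allowing noncommutative bases. The use of the comultiplication of an unknown
decomposition comes from \cite{PV2,Io,IPV}, and we rely on the cohomology
vanishing theorem of \cite{IPV}. Berbec and Vaes \cite{BV} proved superrigidity
for the analogue of $\cG$ over left-right actions with $H$ torsion free, and
Donvil and Vaes \cite{DV} treated cocycle twists. In these superrigidity
theorems the unknown algebra $B$ is abelian. Arbitrary $B$ were recently handled
by Fern\'andez Quero, Ioana and Tan \cite{FIT}, who constructed factors with no
decomposition by an infinite group. To our knowledge, no action of a
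non-amenable group on the AFD $\mathrm{II}_1$ factor was known to be determined
by its crossed product among all actions of that group.

The main new ingredient is in Section \ref{affine}. From the commutation of
different tensor components we construct a random partial map of $\Z^2$, and
recurrence forces this map to be affine. The argument allows an arbitrary
auxiliary algebra of coefficients, which is why $B$ can be arbitrary.

\section{Preparations}

Groups are countable and von Neumann algebras have separable predual. We write
$x\sim y$ if $x\in\T y$.

\subsection{The affine action}
Put $S=\mathrm{SL}(2,\Z)$, and let $I$ be the set $\Z^2$ with the affine action
of $\Gamma$. The stabilizer of $0$ is $S$. The stabilizer of two points is
infinite cyclic, and that of three non-collinear points is trivial. The pair
$(\Gamma,\Z^2)$ has the relative property (T) \cite{Bu}. Hence normalized
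positive definite functions on $\Gamma$ which tend to $1$ pointwise do so
uniformly on $\Z^2$ \cite{Jo}. The next lemma is well known.

\begin{lemma}\label{haar}
A finite $S$-invariant measure $\nu$ on $\T^2$ without atoms is a multiple of
the Haar measure.
\end{lemma}

\begin{proof}
For $n\ne0$, the subgroup $C=\{(x,y)\mid y^n=1\}$ has infinitely many
$S$-translates with pairwise finite intersections. So $\nu(C)=0$. Averaging
$\widehat\nu(n,0)=\widehat\nu(n,nm)$ over $m$ gives
$\widehat\nu(n,0)=\int_Cx^n\,d\nu=0$. Every non-zero vector is in the
$S$-orbit of some $(n,0)$.
\end{proof}

\subsection{Representations with operator coefficients}\label{reps}
Let $K$ be a group with a scalar $2$-cocycle $\Omega$. The letter $Q$ always
denotes the tensor product of a finite von Neumann algebra with $B(\ell^2)$,
with a trace $\Tr$. An element $y$ of $\cM=L_\Omega(K)\ot Q$ has a Fourier
expansion $\sum_xu_x\ot y(x)$. We write $P_E(y)$ for the partial sum over
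$E\subset K$.

A \emph{representation} of a group $G$ in $\cM$ is a projective unitary
representation $v$ in a corner $p\cM p$, and $p$ is its support. It is
\emph{finite} if $\Tr p<\infty$, and \emph{genuine} if its $2$-cocycle is
trivial. It \emph{lies in} a subgroup $K_1$ if
$v(G)\subset L_\Omega(K_1)\ot Q$. An \emph{intertwiner} from $v'$ to $v$ is an
element $\xi=p\xi p'$ with $v_g\xi=\xi v'_g$. Equivalence is given by partial
isometries, and direct sums are formed with isometries of $Q$.

For finite $v$, the following are equivalent by Popa's theorem
\cite[Theorem 2.1, Corollary 2.3]{Po2}. We then write $v\prec K_1$.
\begin{itemize}
\item[(a)] There is a non-zero intertwiner $\xi$ to $v$ from a finite
representation $\psi$ lying in $K_1$.
\item[(b)] $\inf_g\|P_{FK_1F}(v_g)\|_2>0$ for some finite $F\subset K$.
\item[(c)] The $L^2$-space of the basic construction for
$L_\Omega(K_1)\ot Q\subset\cM$ has a non-zero vector $X=pXp$ commuting with
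$v(G)$.
\end{itemize}
We use the standard complements (see \cite[Section 2.1]{IPV}). The relation
depends only on $v(G)''$. It is unchanged if we conjugate $K_1$, or pass to
subgroups of finite index in $G$ or $K_1$. If (b) holds for a finite union of
subgroups, then it holds for one of them. In (a), we can cut $\psi$ so that
$P_{K_1}(\xi^*\xi)$ is invertible on the support of $\psi$. Then
$\psi\prec K_2$ inside $K_1$ implies $v\prec K_2$.

\begin{lemma}\label{support}
Let $v$ be finite, and let $\xi\ne0$ be an intertwiner from $v'$ to $v$.
\begin{enumerate}
\item If $v'_g$ is supported on $E_g$, then
$\inf_g\|P_{FE_gF^{-1}}(v_g)\|_2>0$ for some finite subset $F$ of the Fourier
support of $\xi$.
\item If $v$ lies in $K_1$, $v'$ lies in $K_2$ and $P_{K_1xK_2}(\xi)\ne0$, then
$v\prec K_1\cap xK_2x^{-1}$ inside $K_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate $\xi$ in $L^2$ by a bounded $\xi_0$ with finite support $F$, so that
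$|\langle v_g,\xi_0v'_g\xi_0^*\rangle|\ge\|\xi\|_2^2/2$ for all $g$. This gives
(1). For (2), apply the same argument to the $L^2$-intertwiner
$P_{K_1xK_2}(\xi)$. The set $K_1\cap FK_2F^{-1}$ is a finite union of two-sided
$K_1$-translates of $K_1\cap xK_2x^{-1}$.
\end{proof}

\begin{lemma}\label{split}
Let $v$ be finite, and suppose $v\not\prec K_1\cap xK_1x^{-1}$ for all
$x\notin K_1$. Then $v\cong v'\oplus v''$, where $v'$ lies in $K_1$ and
$v''\not\prec K_1$.
\end{lemma}

\begin{proof}
Take a maximal family of partial isometries $\xi$ as in (a) with orthogonal
ranges. Each $\xi^*\xi$ commutes with the corresponding $\psi$, so it is
supported on $K_1$ by Lemma \ref{support}(2). Let $v'$ be the direct sum of the
representations $\psi\,\xi^*\xi$.
\end{proof}

\subsection{Regular representations}
Let $v$ have $2$-cocycle $\omega$. We call $v$ \emph{regular} if $pL^2(\cM)$,
with the left action of $G$ and the right action of $Q$, embeds into a multiple
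of $\ell^2G\ot L^2Q$. Here $G$ acts on $\ell^2G$ by the $\omega$-regular
representation. This property passes to subgroups and to subrepresentations.

The cocycles can be removed as follows. Put
$Q^\#=L_\Omega(K)\ot L_{\overline\omega}(G)\ot Q$ and
\[
v^\#_g=\sum_xu_x\ot\big(u^\Omega_x\ot u^{\overline\omega}_g\ot v_g(x)\big)
\in L(K)\ot Q^\#.
\]
This is a genuine representation, and its Fourier coefficients have the same
$2$-norms as those of $v$. If $v$ is regular, then so is $v^\#$, by Fell's
absorption principle applied to $K$ and then to $G$.

\begin{lemma}\label{amen}
Let $v$ be finite and regular with $v\prec K_1$. If $K_1$ is amenable, then so
is $G$. If $K_1$ is finite, then so is $G$.
\end{lemma}

\begin{proof}
Replace $v$ by $v^\#$. The bimodule in (c) is $\ell^2(K/K_1)\ot L^2\cM$. It is
weakly contained in $L^2\cM\ot_QL^2\cM$ if $K_1$ is amenable, and contained in
it if $K_1$ is finite. By regularity, conjugation on
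$pL^2\cM\ot_QL^2\cM p$ is contained in a multiple of the regular representation
of $G$.
\end{proof}

\section{Definition of the actions and their crossed products}

In this section we recall the construction of \cite{Sa} and fix notation. Let
$H^{(I)}$ be the group of finitely supported maps $I\to H$. The map with value
$h$ at $i$ and $0$ elsewhere is denoted by $[h]_i$. Let $\Lambda=\Lambda(H)$ be
the subgroup of maps with sum $0$, and put
\[
\cG=\Lambda\rtimes\Gamma\ \subset\ \cW=H^{(I)}\rtimes\Gamma.
\]
Let $\widetilde N=\bigotimes_IL_\mu(H)$, with canonical unitaries $u_\lambda$,
$\lambda\in H^{(I)}$. For $g=(k,s)\in\Gamma$, define
$\tb_g=\tb_k\tb_s\in\Aut(\widetilde N)$ by
\[
\tb_s(u_\lambda)=u_{s\lambda},\qquad
\tb_k(u_\lambda)=\prod_{i\in I}\chi(\lambda(i))^{\det(k,i)}\,u_{k\lambda}.
\]
For $g'=(k',s')$, the automorphisms $\tb_g\tb_{g'}$ and $\tb_{gg'}$ differ on
$u_\lambda$ by the scalar $\chi(\sum_i\lambda(i))^{\det(k,sk')}$. Thus $\tb$
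restricts to an action $\beta=\beta(H,\mu,\chi)$ on
$N=\{u_\lambda\mid\lambda\in\Lambda\}''$. We put
\[
M=M(H,\mu,\chi)=N\rtimes_\beta\Gamma=L_\Omega(\cG),
\]
where $\Omega$ is the resulting $2$-cocycle.

Write $\mu^*\mu(g,h)=\mu(g,h)\overline{\mu(h,g)}$. Sako's classification
\cite[Theorem 4.1]{Sa} says that $\beta(H',\mu',\chi')$ is conjugate to
$\beta(H,\mu,\chi)$ if and only if some isomorphism $\phi\colon H'\to H$
satisfies
\begin{equation}\label{sako}
\mu'^*\mu'=\mu^*\mu\circ(\phi\times\phi),\qquad\chi'^2=\chi^2\circ\phi.
\end{equation}
The conjugacies are given, modulo scalars, by the maps
$\phi_*\colon\lambda\mapsto\phi\circ\lambda$ for these $\phi$. We extend
$\phi_*$ by the identity of $\Gamma$.

We need two further kinds of automorphisms of $\cG$. For $h\in H$, let
$\alpha_h$ be conjugation by $[h]_0\in\cW$. We put
\[
w^h_g=u_{[h]_0}\tb_g(u_{[h]_0})^*\in N,\qquad\text{so that}\quad
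w^h_gu_g\sim u_{\alpha_h(g)}.
\]
Let $\iota$ be the automorphism induced by the map
$\epsilon=\mathrm{diag}(1,-1)$ of $I$. Permuting the tensor components by
$\epsilon$ conjugates $\beta\circ\iota$ to $\beta(H,\mu,\overline\chi)$. By
\eqref{sako} with $\phi=-1$, it follows that $\beta\circ\iota$ is conjugate to
$\beta$.

A subgroup of finite index in $\Gamma$ has trivial centralizer in $\cW$, and on
such a subgroup $\iota$ is not implemented by an element of $\cW$. An
$L^2$-function which is constant on infinite orbits vanishes on them. So we have
the following fact.
\begin{itemize}
\item[(F)] Let $\delta,\delta'\in\{\id,\iota\}$. An $L^2$-intertwiner between
$u_{\delta(g)}\ot\rho(g)$ and $u_{\delta'(g)}\ot\rho'(g)$, over a subgroup of
finite index in $\Gamma$, belongs to $L^2Q$. It is zero if $\delta\ne\delta'$.
\end{itemize}
Likewise $M$ is a $\mathrm{II}_1$ factor, and conjugation by $\alpha_h(\Gamma)$
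is weakly mixing on $L^2M\ominus\C$.

For $a,b\in\cW$ and $E\subset\cG$, the set $\cG\cap aEb$ is either empty or of
the form $a'\alpha_h(E)b'$. Here $a',b'\in\cG$ and $h\in H$ depend only on $a$
and $b$. This lets us return from $\cW$ to $\cG$.

\begin{lemma}\label{follow}
Let $v$ be a finite representation of a group $G_0$ in $M\ot Q$. Let
$\delta\colon G_0\to\Gamma$ be a homomorphism whose image has finite index.
Suppose that $\inf_g\|P_{F\delta(g)F}(v_g)\|_2>0$ for a finite $F\subset\cW$.
Then $v$ has a non-zero subrepresentation equivalent to
$u_{\alpha_h\delta(g)}\ot\rho(g)$, for some $h\in H$ and some representation
$\rho$ in $Q$.
\end{lemma}

\begin{proof}
There are finite sets $H_0\subset H$ and $F_0\subset\cG$ for which
\[
\sum_{h\in H_0}\ \sum_{a,b\in F_0}
\|v_g(a\,\alpha_h\delta(g)\,b^{-1})\|_2^2
\]
is bounded below. The operators
$\pi_h(g)\zeta=v_g\zeta u_{\alpha_h\delta(g)}^*$ are unitaries of
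$p(B(\ell^2\cG)\ot Q)p$. The inner sum is $\Tr(X\pi_h(g)X\pi_h(g)^*)$, where
$X=p(1_{F_0}\ot1)p$ has finite trace. Consider the orbit of $(X)_{h\in H_0}$
under $(\Ad\pi_h)_h$. The element of minimal $2$-norm in its closed convex hull
is non-zero and invariant.

So some $\pi_h$ commutes with a non-zero projection of finite trace. The range
of this projection is a right $Q$-module isomorphic to $qL^2Q$ for a projection
$q\in Q$. The image $\zeta$ of $q$ satisfies
$v_g\zeta=\zeta(u_{\alpha_h\delta(g)}\ot\rho(g))$ for a representation $\rho$ in
$qQq$. The right support of $\zeta$ belongs to $Q$ by (F), and the polar part of
$\zeta$ gives the equivalence.
\end{proof}

\section{Malleability and rigidity arguments}\label{malleability}

In this section we locate the regular representations of $\Gamma$. We put
$K_S=H^{(I)}\rtimes S$.

\begin{proposition}\label{rigid}
Let $v$ be a finite, genuine, regular representation of $\Gamma$ in
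$L(\cW)\ot Q$. Then $v|_{\Z^2}\not\prec K_S$, and $v$ is equivalent to a
representation lying in $\Gamma$.
\end{proposition}

\begin{proof}
\emph{Step 1: $v|_{\Z^2}\not\prec K_S$.}
The groups $H$ and $S$ have the Haagerup property. Choose proper conditionally
negative definite functions $\ell_H$ and $\ell_S$ on them, with $\ell_H\ge1$ off
$0$. Then
\[
\ell(\lambda,k,s)=\sum_i\ell_H(\lambda(i))+\ell_S(s)
\]
is conditionally negative definite on $\cW$. The functions
$g\mapsto\sum_xe^{-t\ell(x)}\|v_g(x)\|_2^2$ are positive definite on $\Gamma$.
By the relative property (T), the family $(v_k)_{k\in\Z^2}$ is \emph{tight},
meaning that $\sup_k\|P_{\{\ell>R\}}(v_k)\|_2\to0$ as $R\to\infty$.

Suppose that $v|_{\Z^2}\prec K_S$. For finite $F$, the set
$FK_SF\cap\{\ell\le R\}$ is covered by finitely many cosets of $H^{(I)}$. Hence
$v|_{\Z^2}\prec H^{(I)}$. Take $\xi$ and $\psi$ as in (a), with
$P_{H^{(I)}}(\xi^*\xi)$ invertible. Since $\sqrt\ell$ is subadditive, tightness
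is preserved under multiplication by fixed elements. The identity
$P_{H^{(I)}}(\xi^*\xi)\psi_k=P_{H^{(I)}}(\xi^*v_k\xi)$ thus shows that $\psi$ is
tight. By Lemma \ref{amen}, $\psi\not\prec\{1\}$.

Normalize the trace so that $\|\psi_k\|_2=1$. For $J\subset I$, let $|k|_J$ be
the $2$-norm distance from $\psi_k$ to the subalgebra
$L(H^{(I\setminus J)})\ot Q$. This is a symmetric subadditive function of $k$.
For finite $J$, only finitely many $\lambda$ supported on $J$ satisfy
$\ell(\lambda)\le R$. Since $\psi$ is tight and $\psi\not\prec\{1\}$, we can
recursively choose $k_n\in\Z^2$ and disjoint finite sets $J_n$ with
$|k_n|_{J_n}^2\ge1/2$.

An element $\lambda$ with $\ell(\lambda)\le R$ is non-zero on at most $R$ of the
sets $J_n$. So tightness gives, for every $\varepsilon>0$, a number
$C(\varepsilon)$ with
\[
\#\{n\mid|k|_{J_n}>\varepsilon\}\le C(\varepsilon)\qquad\text{for all }k.
\]
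Fix $m>C(1/2)$. By this bound and Ramsey's theorem, there are $m$ indices such
that $|k_n|_{J_{n'}}\le1/(5m)$ for any two distinct ones. The sum $k$ of the
corresponding $k_n$ satisfies $|k|_{J_n}\ge1/\sqrt2-1/5>1/2$ for these $m$
indices. This is a contradiction.

\emph{Step 2: $v|_{\Z^2}\prec\Gamma$.}
We may assume that $H$ is infinite. Indeed, we can replace $H$ by $H\oplus\Z$
and return by (b), using the retraction onto $\cW$. Then $L(H)$ is diffuse
abelian. The rotations of a pair of Gaussian variables give a flow $\theta_t$
and an involution $\kappa$ on $L(H)\ot L(H)$ with
\[
\theta_1(x\ot1)=1\ot x,\qquad\kappa(x\ot1)=x\ot1,\qquad
\kappa\theta_t=\theta_{-t}\kappa.
\]
Extend them to $L((H\oplus H)^{(I)}\rtimes\Gamma)\ot Q$, acting trivially on
$L\Gamma\ot Q$. We regard $\cW$ as $(H\oplus0)^{(I)}\rtimes\Gamma$.

For small $t=2^{-n}$, the relative property (T) gives a non-zero partial
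isometry $a$ with $v_ka=a\theta_t(v_k)$ for all $k\in\Z^2$. For $x\notin\cW$,
the group $\cW\cap x\cW x^{-1}$ is virtually contained in a conjugate of $K_S$.
By Step 1 and Lemma \ref{support}(2), $aa^*$ is supported on $\cW$, so it is
fixed by $\kappa$. Then $\theta_t(\kappa(a)^*a)$ is a non-zero partial isometry
with the same property for $2t$. Repeating this, we reach $t=1$. The
representation $\theta_1(v)$ lies in $\cW_2=(0\oplus H)^{(I)}\rtimes\Gamma$.
Since $\cW\cW_2$ is the whole group, Lemma \ref{support}(2) gives
$v|_{\Z^2}\prec\cW\cap\cW_2=\Gamma$.

\emph{Step 3.}
For $x\in\cW\setminus\Gamma$, the group $\Gamma\cap x\Gamma x^{-1}$ is the
stabilizer of a non-zero $\lambda$. So it is virtually contained in a conjugate
of $S$. By Lemma \ref{split}, we may write $v|_{\Z^2}=v'\oplus v''$, where $v'$
lies in $\Gamma$ and $v''\not\prec\Gamma$. As $\Z^2$ is normal, every $v_g$
preserves this decomposition. Then $v''$ extends to a regular representation of
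$\Gamma$, and Step 2 gives $v''=0$. Finally, $v_g$ intertwines two
representations of $\Z^2$ lying in $\Gamma$. It is supported on $\Gamma$ by
Lemma \ref{support}(2) and Step 1.
\end{proof}

We can now describe all weak $1$-cocycles of $\beta$, including those supported
on a projection. This extends \cite[Theorem 6.6]{Sa}.

\begin{theorem}\label{cocycle}
Let $f\in N$ be a non-zero projection. Let $w_g\in N$ be such that
$g\mapsto w_gu_g$ is a projective representation of $\Gamma$ in $fMf$. Then
$f=1$, and there are $h\in H$ and a unitary $y\in N$ with
$w_g\sim yw^h_g\beta_g(y)^*$. In particular, if $N$ is a factor, every action
which is outer conjugate to $\beta$ is conjugate to $\beta$.
\end{theorem}

\begin{proof}
We take $Q=B(\ell^2)$. The representation $v_g=w_gu_g$ is regular, since
$\tr v_g=0$ for $g\ne1$. Apply Proposition \ref{rigid} to $v^\#$. This gives a
finite $F\subset H^{(I)}$ with $\inf_g\|P_{F\Gamma F}(v_g)\|_2>0$. As $v_g$ is
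supported on $\Lambda g$, we may replace $F\Gamma F$ by $FgF$. By Lemma
\ref{follow}, $v$ contains some $w^h_gu_g\ot\rho(g)$, whose support has trace
$\dim\rho\ge1$.

Hence $f=1$ and $w_gu_gy\sim yw^h_gu_g$ for a unitary $y\in M$. The $2$-norms of
the $N$-valued Fourier coefficients of $y$ are constant on conjugacy classes of
$\Gamma$, so $y\in N$. The automorphism $\Ad(yu_{[h]_0})$ of $N$ conjugates
$\beta$ to $\Ad w_g\circ\beta_g$.
\end{proof}

\section{Commuting copies and affine maps}\label{affine}

In this section we prove the main technical result. Let $\mathrm{Aff}$ be the
countable group of invertible affine maps of $\Q^2$. Fix a set $\Phi$ of
representatives of the cosets $\Gamma\phi$, containing $\id$ and $\epsilon$. The
subgroup $\Gamma_\phi=\Gamma\cap\phi^{-1}\Gamma\phi$ has finite index in
$\Gamma$.

\begin{theorem}\label{key}
Let $v$ be a countable direct sum of finite, genuine, regular representations of
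$\Gamma$ in $\cM=L(\cW)\ot Q$, with support $p$. Let $\cA_0\subset p\cM p$ be a
self-adjoint set commuting with $v(S)$. Suppose that the sets
$\cA_k=v_k\cA_0v_k^*$, $k\in I$, commute with each other. Then, after
conjugation by a partial isometry, $p=p'+\sum_{\phi\in\Phi}q_\phi$ for
projections which commute with all $\cA_k$ and satisfy the following.
\begin{enumerate}
\item $p'$ commutes with $v(\Gamma)$, and $v_gp'$ and $\cA_kp'$ are supported on
$\Gamma$.
\item $q_\phi\in Q$, and $v_gq_\phi\in u_{\phi g\phi^{-1}}\ot q_\phi Qq_\phi$
for $g\in\Gamma_\phi$.
\item $\cA_kq_\phi$ is supported on $[H]_{\phi(k)}$ if $\phi(k)\in I$, and is
contained in $Q$ otherwise.
\end{enumerate}
\end{theorem}

We first fix some notation. Put $\cL=L\Gamma\ot Q$. For a countable
$\Gamma$-set $J$, put $\cB_J=(\ell^\infty(J)\rtimes\Gamma)\ot Q\supset\cL$, and
let $e_j$ be the indicator function of $j\in J$. For an orbit $O=\Gamma j$, the
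algebra $\cB_O=1_O\cB_J$ is the basic construction for
$L(\mathrm{Stab}\,j)\ot Q\subset\cL$. Summation over $J$ defines an operator
valued weight $T$ from $\cB_J$ to $\cL$, with $T(xe_jx^*)=xx^*$ for $x\in\cL$.
For $X\in\cB_I$, we denote by $X^{(m)}\in\cB_{I^n}$ its copy in the $m$-th
coordinate. Summation over $J$ alone is a $\cB_{J'}$-bimodular weight on
$\cB_{J\times J'}$, and this gives the following rule.
\begin{itemize}
\item[($*$)] Let $X\in\cB_J^+$ with $T(X)$ bounded. If $X$ commutes in
$\cB_{J\times J'}$ with a projection $Y\in\cB_{J'}$, then $T(X)$ commutes with
$Y$.
\end{itemize}

\begin{lemma}\label{section}
Let $F\in\cB_J$ be a projection with $T(F)\le1$. For each orbit $O=\Gamma j$, we
have $F1_O=\xi e_j\xi^*$ for a partial isometry $\xi\in\cL$ with
$\xi^*\xi\in L(\mathrm{Stab}\,j)\ot Q$. The elements $d_O=T(F1_O)$ are mutually
orthogonal projections, and $d_OF=F1_O$.
\end{lemma}

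\begin{proof}
The projection $e_j$ is properly infinite with central support $1_O$. So
$F1_O=VV^*$ with $V^*V\le e_j$. Since $T(VV^*)\le1$, the pull-down lemma
\cite[Proposition 2.2]{ILP} gives $V=\xi e_j$ with $\xi\in\cL$ and
$\xi\xi^*=T(F1_O)\le1$. The expectation of $\xi^*\xi$ onto
$L(\mathrm{Stab}\,j)\ot Q$ is a projection, because $V^*V$ is one. A positive
contraction whose image under a faithful expectation is a projection equals that
projection. Thus $\xi$ has the stated properties and $d_O=\xi\xi^*$. The
remaining claims follow from $\sum_Od_O\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
\emph{Step 1: the form of $\cA_0$.}
Let $v^j$ be the summands of $v$, with supports $p^j$. By Proposition
\ref{rigid}, we may assume that they lie in $\Gamma$. Apply Lemmas \ref{split}
and \ref{amen} to $v^j|_S$ and $S\subset\Gamma$. We may then assume that there
are projections $z^j\le p^j$ commuting with $v(S)$ such that $v|_Sz^j$ lies in
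$S$, while $v|_S(p^j-z^j)\not\prec S$ inside $\Gamma$. Put $z=\sum z^j$.

Let $y\in\cA_0$. By Lemma \ref{support}(2), $(p^j-z^j)y\in\cL$. Then
$(p^j-z^j)yz=0$ by the choice of $z^j$, so $y$ commutes with $z$. For $x\in\cW$,
the group $S\cap xSx^{-1}$ is amenable unless $x\in[H]_0\times S$. By Lemmas
\ref{support}(2) and \ref{amen}, $yz$ is supported on $[H]_0\times S$. Thus
\[
y=b+\sum_{h\ne0}u_{[h]_0}a_h,\qquad b\in\cL,\quad a_h\in z(LS\ot Q)z,
\]
and $b$ commutes with the projection $E_0=e_0z\in\cB_I$.

For $y\in\cA_k$ and $h\ne0$, put $b(y)=P_\Gamma(y)$. Let $A_h(y)\in\cB_I$ be the
element whose coefficient at $e_iu_g$ is $y([h]_ig)$. These constructions
commute with conjugation by elements of $\cL$. For $k=0$ we have
$A_h(y)=e_0a_h$. So in general $A_h(y)=E_kA_h(y)E_k$, where $E_k=v_kE_0v_k^*$.

\emph{Step 2: the projections $E_k$ are mutually orthogonal.}
Since $v^j|_{\Z^2}\not\prec S$, conjugation by $v(\Z^2)$ has no eigenvector in
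$p^jL^2(\cB_I)p^j$. The vector $e_0z^j$ is $S$-invariant. By Lemma \ref{haar},
its spectral measure is a multiple of the Haar measure. So it is orthogonal to
its translates, and the claim follows. Equivalently, $P_S(zv_kz)=0$ for
$k\ne0$.

\emph{Step 3: commutation.}
Let $y\in\cA_0$ and $y'\in\cA_k$ with $k\ne0$. We write $b,A_h$ and $b',A'_h$
for their components. By Step 2, the products $(y-b)(y'-b')$ and $(y'-b')(y-b)$
only involve configurations with exactly two non-zero entries. Compare the
coefficients of $yy'=y'y$ at $[h]_ig$, and at $([h]_i+[h']_{i'})g$ for
$i\ne i'$. We get
\begin{gather}
[b,A'_h]=[b',A_h]\quad\text{in }\cB_I,\label{one}\\
[A_h^{(1)},A_{h'}'^{(2)}]=[A_h'^{(1)},A_{h'}^{(2)}]
\quad\text{in }\cB_{I^2}.\label{two}
\end{gather}
Here all four products in \eqref{two} vanish on the diagonal of $I^2$, again by
Step 2. The calculation is immediate for finite Fourier sums. It extends by
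$L^2$-continuity, after multiplying by $p^j$ on the left and replacing the sums
over $h$ by Fej\'er means.

The left side of \eqref{one} is annihilated by $E_0$ on both sides. The right
side vanishes when compressed by $1-E_0$. So both sides are zero. The left side
of \eqref{two} has range under $E_0^{(1)}\vee E_k^{(2)}$, and the right side has
range under $E_k^{(1)}\vee E_0^{(2)}$. Off the diagonal these projections are
orthogonal. So both sides of \eqref{two} are zero as well.

Let $f_k\le E_k$ be the join of the ranges of all $A_h(y)$, $y\in\cA_k$. Then
$f_0=e_0r_0$ for a projection $r_0\in LS\ot Q$, and $v_gf_kv_g^*=f_{gk}$. Put
$r_k=T(f_k)=v_kr_0v_k^*$. As the sets $\cA_k$ are self-adjoint, we have shown
that
\begin{equation}\label{comm}
[b(y),f_l]=0,\qquad[A_h(y)^{(1)},f_l^{(2)}]=0\qquad(y\in\cA_k,\ l\ne k).
\end{equation}
It follows that $f_k^{(1)}$ and $f_l^{(2)}$ commute for $k\ne l$. For $k=l$ this
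is clear from the form of $f_0$.

\emph{Step 4: an abelian algebra.}
For $\mathbf k=(k_1,\dots,k_n)$, consider the projection
$F_{\mathbf k}=f_{k_1}^{(1)}\cdots f_{k_n}^{(n)}$ in $\cB_{I^n}$. By ($*$), the
$r_k$ commute with all $f_l$, and hence with each other. Summing over one
coordinate at a time gives $T(F_{\mathbf k})=r_{k_1}\cdots r_{k_n}$. Lemma
\ref{section} provides projections $d(\mathbf k,O)=T(F_{\mathbf k}1_O)$ for the
orbits $O\subset I^n$. By ($*$) they commute with all $f_l$, so they generate an
abelian algebra $\cD$. We have $v_gd(\mathbf k,O)v_g^*=d(g\mathbf k,O)$.

Let $\varphi=\sum_jc_j\Tr(p^j\cdot p^j)$, with suitable $c_j>0$. This is a
faithful normal state on $p\cL p$ which is invariant under $\Ad v$. By
Poincar\'e recurrence in $\cD$, the projection $r=\bigvee_kr_k$ equals
$\bigvee_{k\ne0}r_k$. By \eqref{comm}, it commutes with $b(y)$ for $y\in\cA_0$.
Also $y-b(y)=r_0(y-b(y))r_0$. So $p'=p-r$ commutes with all $\cA_k$ and
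satisfies (1).

We claim that $r$ is the join of the $d(\mathbf k,O)$, where $O$ runs over the
orbits of non-collinear triples. Let $d$ be the difference of the two
projections. It commutes with $v(\Gamma)$. If $d\ne0$, then $dr_0r_k\ne0$ for
some $k\ne0$, by recurrence. So $d\,d((0,k),O_n)\ne0$ for one of the orbits
$O_n=\{(i,i')\mid\gcd(i'-i)=n\}$, $n\ge1$. The infinitely many projections
$x_l=d\,d((0,l),O_n)$, $l\in Sk$, all have the same positive $\varphi$-value.

Let $x$ be a product $x_{l_1}x_{l_2}x_{l_3}$ with distinct indices. By Lemma
\ref{section}, $xF_{(0,l_1,l_2,l_3)}$ is supported on quadruples of distinct
collinear points with $\gcd(i_m-i_0)=n$ for $m=1,2,3$. There are no such
quadruples. Applying $T$, we get $x=0$. Hence $\sum_lx_l\le2$, a contradiction.
This proves the claim.

\emph{Step 5: a random partial map.}
Partition $r$ into projections $d\in\cD$, each lying under some $d(\mathbf k,O)$
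with $O=\Gamma\mathbf i$ an orbit of non-collinear triples. The stabilizer of
$\mathbf i$ is trivial. By Lemma \ref{section},
$dF_{\mathbf k}1_O=\xi e_{\mathbf i}\xi^*$ with $\xi\xi^*=d$ and
$\xi^*\xi\in Q$. This projection commutes with $f_l^{(4)}$. Therefore
$e_{\mathbf i}$ commutes with $(\xi^*f_l\xi)^{(4)}$, which forces
$\xi^*f_l\xi\in\ell^\infty(I)\ot Q$.

Conjugate by the direct sum of these $\xi$ and $p'$. We may now assume that
$r\in Q$ and $f_k=\sum_ie_i\ot q_{i,k}$ with commuting projections
$q_{i,k}\in Q$. They are orthogonal for fixed $k$, because $T(f_k)\le1$. They
are orthogonal for fixed $i$, by Step 2. So they define a spectral measure
$q(\cdot)$, of total mass $r$, on the standard Borel space of partial injections
$\phi$ of $I$. It satisfies $q\{\phi\mid\phi(k)=i\}=q_{i,k}$. By Step 4, the
image of almost every $\phi$ is not collinear.

Taking Fourier coefficients in $v_gf_k=f_{gk}v_g$, we get
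\begin{equation}\label{cov}
v_g(\gamma)\,q(E)=q(\gamma Eg^{-1})\,v_g(\gamma)\qquad(g,\gamma\in\Gamma)
\end{equation}
for all Borel sets $E$. Hence $\varphi\circ q$, restricted to the sets $E$ with
$\Gamma E=E$, is a finite measure invariant under the right action of $\Gamma$.

\emph{Step 6: almost every $\phi$ is the restriction of an element of
$\mathrm{Aff}$.}
Let $D$ be the domain of $\phi$. All statements below hold almost everywhere.

First, $\phi$ maps collinear triples to collinear triples. Indeed, let
$\mathbf k$ be collinear and $O$ non-collinear. Then $p^jF_{\mathbf k}1_Op^j$
has finite trace in the basic construction for $Q\subset\cL$. It commutes with
the infinite stabilizer of $\mathbf k$, so it vanishes by Lemma \ref{amen}.

Next, $\phi$ maps parallel segments $kl$ and $mn$ with endpoints in $D$ to
parallel segments. We may assume that they are on different lines. Let
$\sigma\ne1$ be an element of $\Gamma$ fixing $k$ and $l$. Apply Poincar\'e
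recurrence under $\sigma$ to the level sets of
$\det(\phi l-\phi k,\phi m-\phi k)$. We find a point $m'=\sigma^jm\ne m$ of $D$
with the same determinant. So $\phi m'-\phi m$ is parallel to $\phi l-\phi k$.
Since $m,m',n$ are collinear, so is $\phi n-\phi m$.

The set $D$ is a non-empty stationary random subset of $\Z^2$, so it has
positive density. By the theorem of Furstenberg and Katznelson \cite{FK}, it
contains a homothetic copy of every finite subset of $\Z^2$. Thus $\phi$ induces
a map on all rational directions. Choose $t_1,t_2\in\Z^2$ whose directions have
distinct images, spanned by $w_1$ and $w_2$. For every $R$, the set $D$ contains
a grid $\{a+n(it_1+jt_2)\mid|i|,|j|\le R\}$. On this grid $\phi$ has the form
$\phi(a)+x_iw_1+y_jw_2$. The diagonals of all cells have parallel images, so
$(x_i)$ and $(y_j)$ are arithmetic progressions.

Hence, on every finite set of directions, the induced map agrees with an element
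of $\mathrm{PGL}(2,\Q)$. Such an element is determined by three directions. So
there is one $L\in\mathrm{GL}(2,\Q)$ with
$L^{-1}(\phi k-\phi l)=c_{kl}(k-l)$ for all distinct $k,l\in D$, where the
$c_{kl}$ are scalars. They agree on the sides of every non-degenerate triangle.
So they are all equal, and $\phi$ is affine.

\emph{Step 7: conclusion.}
For $\phi\in\mathrm{Aff}$, let $q_\phi$ be the spectral projection of the set of
restrictions of $\phi$. Then $\sum q_\phi=r$. Conjugate by
$p'+\sum_{\phi\in\Phi,\gamma\in\Gamma}u_\gamma^*\ot q_{\gamma\phi}$. We may then
assume that $q_\phi=0$ for $\phi\notin\Phi$. Now \eqref{cov} gives (2).

The affine extension of $\phi$ is determined by its values off any one point
$k$. Let $y\in\cA_k$, and let $c$ be the coefficient of $b(y)r$ at $u_\gamma$,
or that of $A_h(y)$ at $e_iu_\gamma$. As in \eqref{cov}, the relations
\eqref{comm} give $cq_\phi=q_{\gamma\phi}c$ for all $\phi\in\mathrm{Aff}$. So
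$c=0$ unless $\gamma=1$, and $y$ commutes with every $q_\phi$. Finally,
$A_h(y)=f_kA_h(y)$ shows that $A_h(y)q_\phi$ can be non-zero only at the point
$i=\phi(k)$. This proves (3).
\end{proof}

\section{Classification up to stable isomorphism}\label{iso}

In this section $M$ is as above, and $\cG'\subset\cW'$ are the groups associated
with a second abelian group $H'\ne\{0\}$.

Let $v$ be a finite representation of $\cG'$ in $M\ot Q$ which is regular on
$\alpha_a(\Gamma)$ for every $a\in H'$. Let $\pi$ be the representation of
$\cW'$ induced from $v^\#$. It takes values in
$L(\cW)\ot Q^\#\ot B(\ell^2H')$, and we absorb the last factor into $Q^\#$. Its
restriction to $\cG'$ is $\bigoplus_av^\#\circ\alpha_a$. So Theorem \ref{key}
applies to $\pi|_\Gamma$ and $\cA_0=\pi([H']_0)$. We may assume that $\pi$ has
the form given there. We call $\pi$, together with the isometric intertwiner
$\xi$ from $v^\#$ to $\pi|_{\cG'}$, the \emph{model} of $v$. By Lemma
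\ref{support}(1),
\begin{equation}\label{degenerate}
p'\xi\ne0\quad\Longrightarrow\quad v\prec\alpha_h(\Gamma)
\text{ for some }h\in H.
\end{equation}

We call $v$ \emph{admissible} if it is finite and regular, its commutant in its
corner is trivial, and $v\not\prec K$ for every subgroup $K\subset\cG$ of
infinite index. This notion is invariant under automorphisms of $\cG'$.

\begin{proposition}\label{normal}
Let $v$ be admissible. Then $v$ or $v\circ\iota$ is equivalent to a
representation with the following \emph{normal form}. There are representations
$\rho_h$ of $\Gamma$ in $Q$, $h\in H$, with mutually orthogonal supports $d_h$,
such that
\begin{enumerate}
\item $v_g=\sum_hw^h_gu_g\ot\rho_h(g)$ for $g\in\Gamma$;
\item $d_hv_\lambda d_{h'}$ is supported on $[h-h']_0+H^{(\supp\lambda)}$ for
$\lambda\in\Lambda(H')$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the model of $v$, we have $p'\xi=0$ by \eqref{degenerate}. Suppose that
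$q_\phi\xi\ne0$. If $J=I\setminus\phi^{-1}(I)$ is not empty, then it is
infinite. On the infinite group of all $\lambda\in\Lambda(H')$ supported on $J$,
the representation $\pi q_\phi$ takes values in $Q^\#$. This contradicts Lemma
\ref{amen}. So $\phi(I)\subset I$.

On the subgroup $\Lambda(H')\rtimes\Gamma_\phi$ of finite index, $\pi q_\phi$
lies in $K=H^{(\phi(I))}\rtimes\phi\Gamma_\phi\phi^{-1}$. For $a,b\in\cW$, the
set $\cG\cap aKb$ is empty or a coset of $\cG\cap aKa^{-1}$. If $\phi(I)\ne I$,
these subgroups have infinite index. This is excluded by Lemma \ref{support}(1)
and admissibility. Hence $\phi\in\{\id,\epsilon\}$.

Lemmas \ref{support}(1) and \ref{follow} now apply to every non-zero
subrepresentation of $v|_\Gamma$, with $\delta=\id$ or $\delta=\iota$. By
maximality, we may assume that
\[
v_g=\sum_{\delta\in\{\id,\iota\}}\sum_{h\in H}
w^h_{\delta(g)}u_{\delta(g)}\ot\rho_{\delta,h}(g),
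\]
with orthogonal supports $d_{\delta,h}\in Q$. Put
$t=\sum u_{[h]_0}\ot d_{\delta,h}\in L(\cW)\ot Q^\#$ and
$d_\delta=\sum_hd_{\delta,h}$. Then
$t^*v^\#_gt\,d_\delta\in u_{\delta(g)}\ot Q^\#$. By (F), $\xi t$ belongs to
$Q^\#$ and carries $d_{\id}$ under $q_{\id}$ and $d_\iota$ under $q_\epsilon$.

Since $t^*v^\#_\lambda t=(\xi t)^*\pi(\lambda)\xi t$, the projections $d_\delta$
commute with $v$. So one of them is zero. Replacing $v$ by $v\circ\iota$ if
necessary, we may assume that $d_\iota=0$. Then $t^*v^\#_\lambda t$ is supported
on $H^{(\supp\lambda)}$ by Theorem \ref{key}(3), and this is (2).
\end{proof}

The next proof is an operator valued form of the triangle argument in
\cite[Section 4]{Sa}.

\begin{lemma}\label{triangle}
Let $v$ be admissible and in normal form, with only one $d_h$ non-zero. Then
$v_x=u_{\delta(x)}\ot\rho(x)$ for all $x\in\cG'$. Here $\rho$ is a
representation in $Q$, and $\delta=\alpha_h\phi_*$ for an isomorphism
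$\phi\colon H'\to H$.
\end{lemma}

\begin{proof}
We use $\Omega$ only modulo scalars, so we may relabel $\cG$ by $\alpha_h$ and
assume that $h=0$. Fix $a\in H'$. For $k\ne l$ write
\[
X_{kl}=v_{[a]_k-[a]_l}=\sum_{j\in H}u_{[j]_k-[j]_l}\ot c_{kl}(j).
\]
For distinct $k,l,m$ we have $X_{km}\sim X_{kl}X_{lm}\sim X_{lm}X_{kl}$.
Comparing coefficients gives
\[
c_{km}(j)\sim c_{kl}(j)c_{lm}(j)\sim c_{lm}(j)c_{kl}(j),\qquad
c_{kl}(j)c_{lm}(j')=0\quad(j\ne j').
\]
So the range of $c_{km}(j)$ is contained in those of $c_{kl}(j)$ and
$c_{lm}(j)$. By symmetry, the range projection $e(j)$ of $c_{kl}(j)$ does not
depend on $(k,l)$. Therefore it commutes with $v(\Gamma)$.

Given $\lambda$, choose $k,l\notin\supp\lambda$. The coefficients of
$v_{\pm\lambda}$ commute with $c_{kl}(j)$ up to scalars, so they commute with
$e(j)$. By admissibility, $e(j)$ is $0$ or $d_0$. Since $c_{kl}(j)e(j')=0$ for
$j\ne j'$, exactly one $j=\phi(a)$ occurs.

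It follows that every $v_x$ has a one-point support $\delta(x)$, and that
$\delta=\phi_*$ is a homomorphism. Its kernel is finite by Lemma \ref{amen}, and
its image has finite index by admissibility. So $\phi$ is bijective.
\end{proof}

\begin{theorem}\label{classification}
Let $M'=M(H',\mu',\chi')$ and $t>0$, and let $\theta\colon M'\to M^t$ be an
isomorphism. Then $t=1$. After unitary conjugation,
$\theta(u_x)\sim u_{\delta(x)}$, where $\delta=\alpha_h\phi_*$ or
$\delta=\alpha_h\phi_*\iota$. Moreover, the following are equivalent.
\begin{enumerate}
\item $M'$ and $M$ are stably isomorphic.
\item $\beta(H',\mu',\chi')$ and $\beta(H,\mu,\chi)$ are conjugate.
\item Some isomorphism $H'\to H$ satisfies \eqref{sako}.
\end{enumerate}
\end{theorem}

\begin{proof}
The representation $v_x=\theta(u_x)$ in $M\ot B(\ell^2)$ is admissible. In its
normal form, each $d_hB(\ell^2)d_h$ is a finite dimensional subspace of the
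image of $M'$ which is invariant under $\Ad v(\Gamma)$. By weak mixing, there is
a single $d_h$ and it has rank one. So $t=1$, and Lemma \ref{triangle} gives the
form of $\theta$.

Thus $\theta$ restricts to a conjugacy between $\beta(H',\mu',\chi')$ and
$\Ad w^h_g\circ\beta_g$, possibly composed with $\iota$. Both actions are
conjugate to $\beta$. This proves that (1) implies (2). The converse is clear,
and (2) is equivalent to (3) by Sako's theorem.
\end{proof}

\begin{corollary}\label{out}
Let $\Aut(H,\mu^*\mu,\chi^2)$ be the group of automorphisms of $H$ preserving
$\mu^*\mu$ and $\chi^2$. There is an exact sequence
\[
1\to\Z/12\Z\to\Out(M)\to
\ker(\chi^2)\rtimes\big(\Aut(H,\mu^*\mu,\chi^2)\times\Z/2\Z\big)\to1.
\]
\end{corollary}

\begin{proof}
The automorphisms $\alpha_h\phi_*$ and $\alpha_h\phi_*\iota$ form a group which
embeds into $\Out(\cG)$. The kernel of $\theta\mapsto\delta$ is the character
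group of $\cG$. This equals that of $S$, namely $\Z/12\Z$, because $\Lambda$ and
$\Z^2$ have trivial coinvariants.

It remains to see which $\delta$ lift to $M$. The representation $w^h_gu_g$ has
$2$-cocycle $\overline{\chi(h)}^{\det(k,sk')}$. If this is a coboundary,
restriction to $\Z^2$ gives $\chi(h)^2=1$. Conversely, $(-1)^{\det(k,sk')}$ is
the coboundary of $(-1)^{\gcd(k)}$ by \cite[Lemma 2.1]{Sa}. So $\chi(h)^2=1$ is
necessary for $\delta$ to lift, and in that case $\alpha_h$ lifts. The
automorphism $(-1)_*\iota$ always lifts. By Sako's theorem, $\phi_*$ lifts
exactly when $\phi\in\Aut(H,\mu^*\mu,\chi^2)$.
\end{proof}

\section{Classification of crossed product decompositions}

In this section we prove the main theorem. For a homomorphism
$q\colon\cG\to G$ and $s\in G$, let $M^q_s$ be the weakly closed span of
$\{u_x\mid q(x)=s\}$.

\begin{theorem}\label{main}
Let $M=M(H,\mu,\chi)$. Suppose that $M=B\rtimes_\sigma G$ for a trace preserving
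action of an ICC group $G$ on a finite von Neumann algebra $B$, with
implementing unitaries $U_s$. Then there exist
\begin{itemize}
\item a homomorphism $q\colon\cG\to G$ whose image $G_1$ has finite index,
\item a $G_1$-invariant central projection $z\in B$ with
$\sum_{s\in G/G_1}\sigma_s(z)=1$,
\item a partial isometry $y\in M$ with $y^*y=z$ and $f=yy^*\in M^q_1$,
\end{itemize}
such that $y(BzU_s)y^*=fM^q_sf$ for all $s\in G_1$. In particular, if $B$ is a
factor, then $q$ is onto, $y$ is unitary and $yBU_sy^*=M^q_s$ for all $s\in G$.
\end{theorem}

We use the comultiplication
\[
\Delta\colon M\to M\ot LG\subset M\ot M,\qquad\Delta(bU_s)=bU_s\ot U_s.
\]
For subalgebras, $\prec$ denotes Popa's intertwining relation in $M$. We also
use \cite[Lemma 2.5, Proposition 2.6]{Va} in the following form. Suppose that
$P\prec B\rtimes C$ for a subgroup $C\subset G$, and that the normalizer of $P$
has trivial relative commutant in $M$. Then for every $\varepsilon>0$ there is a
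finite $F\subset G$ such that the unit ball of $P$ lies within $\varepsilon$ of
the closed span of the $BU_s$, $s\in FCF$.

The next lemma adapts \cite[Proposition 7.2]{IPV}.

\begin{lemma}\label{coaction}\
\begin{enumerate}
\item Let $\mathcal U$ be a group of unitaries of $M$ such that
$\mathcal U''\not\prec B\rtimes C_G(s)$ for all $s\ne1$. Then every vector of
$L^2(M\ot LG)$ with precompact orbit under $\Ad\Delta(\mathcal U)$ belongs to
$\Delta(L^2M)$.
\item The representation $x\mapsto\Delta(u_x)$ is admissible, with
$Q=LG\ot B(\ell^2)$. Only scalars have precompact orbits under conjugation by
it.
\end{enumerate}
\end{lemma}

\begin{proof}
The orthogonal complement of $\Delta(L^2M)$ is the direct sum, over the
non-trivial conjugacy classes of $G$, of the $\Delta(M)$-bimodules generated by
$1\ot U_s$. The inner product of $\Delta(m)(1\ot U_s)\Delta(m')$ with $1\ot U_s$
is $\tr(E(m)m')$, where $E$ is the expectation onto $B\rtimes C_G(s)$. So this
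bimodule is the $L^2$-space of the basic construction for $B\rtimes C_G(s)$. A
finite dimensional invariant subspace with orthonormal basis $(X_i)$ would give
a non-zero invariant element $\sum X_iX_i^*$ of finite trace. This proves (1).

Since $G$ is ICC, (1) applies to $\mathcal U=\T\{u_x\}$. Since $\cG$ is ICC, the
last statement of (2) follows. Let $e_s$ be the projection of $L^2M$ onto the
closure of $BU_s$. The unitary $\sum_se_s\ot U_s$ conjugates $m\ot1$ to
$\Delta(m)$ and commutes with the right action of $LG$. This gives regularity.
Finally, suppose that the representation satisfies $\prec K$. Criterion (b) for
the group of unitaries $bU_s\ot U_s$, $b\in\mathcal U(B)$, gives
$M\prec L_\Omega(K)$. So $K$ has finite index.
\end{proof}

For $\vartheta\in\Aut(\cG)$, put $v^\vartheta_x=\Delta(u_{\vartheta(x)})$. For
every $a\in H$, Proposition \ref{normal} gives a normal form of $v^\vartheta$
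with $\vartheta=\alpha_a$ or $\vartheta=\alpha_a\iota$. As $LG$ is a factor, we
may assume that the $\rho_h$ take values in $LG$, that $\sum d_h=1$, and that
the equivalence is given by a unitary of $M\ot LG$. We call this the
\emph{normal form at $a$}. Put $A_a=L_\Omega(\alpha_a(\Z^2))$.

\begin{proposition}\label{case1}
If $A_a\prec B$, then the normal form at $a$ has only one non-zero $d_h$.
\end{proposition}

\begin{proof}
Let $v$ be the normal form, and put $\varrho_g=\sum_h\rho_h(g)$. The normalizer
of $A_a$ has trivial relative commutant. So the unitaries $v_k$, $k\in\Z^2$, are
uniformly approximated by elements with a fixed finite Fourier support in the
second leg. Hence $\{\varrho_k\mid k\in\Z^2\}$ is precompact in $L^2(LG)$.

We work in $\widetilde N\ot LG$ and put
\[
t=\sum_hu_{[h]_0}\ot d_h,\qquad X_\lambda=t^*v_\lambda t,\qquad
\gamma_g=\tb_g\ot\Ad\varrho_g.
\]
Then $v_g=Y_g(u_g\ot1)$, where $Y_g=t\gamma_g(t)^*(1\ot\varrho_g)$. It follows
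that $\gamma_g(X_\lambda)\sim X_{g\lambda}$. By the normal form, $X_\lambda$ is
supported on $H^{(\supp\lambda)}$, and its coefficient $c$ at $\nu$ satisfies
\begin{equation}\label{degree}
c\,d_h=d_{h-\sum_i\nu(i)}\,c\qquad(h\in H).
\end{equation}

If $\lambda$ and $\lambda'$ have disjoint supports, then $X_\lambda$ and
$X_{\lambda'}$ commute, and so do their coefficients. For arbitrary $\lambda$
and $\lambda'$, choose $k,k'$ far apart with $\varrho_k$ close to
$\varrho_{k'}$, and apply this to $k\lambda$ and $k'\lambda'$. In the limit we
see that the coefficients of all $X_\lambda$ generate an abelian algebra.

Fix $j\in H$ and $\omega\in\widehat H$. Put $X_{kl}=X_{[j]_k-[j]_l}$, and let
$\tau_k$ be the dual action of $\omega$ on the $k$-th tensor component. Since
$X_{km}\sim X_{kl}X_{lm}$, the unitary
\[
Z_k=\tau_k(X_{kl})X_{kl}^*
\]
does not depend on $l\ne k$. So it is supported on $[H]_k$, and
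$\gamma_g(Z_k)=Z_{gk}$. We claim that $Z_k$ is a scalar.

Let $x_k$ be the coefficient of $Z_k$ at $[h]_k$. It satisfies \eqref{degree},
and $\varrho_gx_k\varrho_g^*\sim x_{gk}$. The element $1\ot x_k^*x_l$ commutes
with $t$ and all $X_\lambda$, hence with all $v_\lambda$. Its orbit under
$\Ad v(\Gamma)$ is precompact. By Lemma \ref{coaction}(2), it is a scalar. If
$h=0$, the same argument shows that $x_k$ itself is a scalar.

Suppose that $h\ne0$ and $x_0\ne0$. Then $x_0$ is a multiple of a unitary $x$
with $\varrho_gx\varrho_g^*=c(g)x$, where $c(g)\in\T$. By \eqref{degree},
$t(1\ot x)t^*=u\ot x'$, where $u=u_{[-h]_0}$ and $x'\in LG$ is unitary. This
element commutes with all $v_\lambda$, and
\[
Y_g(\tb_g(u)\ot x')Y_g^*=t\gamma_g(1\ot x)t^*=c(g)\,u\ot x'.
\]
Define $\alpha(nu_g)=c(g)\,un\tb_g(u)^*u_g$ for $n\in N$. The two relations
above say that $\alpha\ot\id$ and $\Ad(1\ot x'^*)$ agree on $v(\cG)$. By its
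definition, $\alpha$ is multiplicative up to a scalar depending on $(g,g')$. The
agreement on $v(\Gamma)$ shows that this scalar is $1$.

So $\alpha\in\Aut(M)$, and $(\alpha\ot\id)\Delta=\Ad W\circ\Delta$ for a unitary
$W\in M\ot LG$. Applying this to the $U_s$, we see that the $2$-norms of the
coefficients of $W$ in the second leg are constant on conjugacy classes. Thus
$W\in M\ot1$ and $\alpha$ is inner. But $\alpha(u_g)\sim u_{\alpha_{-h}(g)}$, so
this contradicts Corollary \ref{out}. The claim is proved.

The claim holds for every $\omega$. So all configurations in the support of
$X_{kl}$ have the same value at $k$, and this value does not depend on $l$. By
equivariance, it does not depend on $k$ either. Since $X_{kl}^*\sim X_{lk}$,
their value at $l$ is the opposite one. By \eqref{degree}, the $d_h$ commute
with all $X_{kl}$, and hence with $v$. So they are scalars.
\end{proof}

\begin{proposition}\label{case2}
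If $A_a\not\prec B$ for all $a\in H$, then the normal form at some $a$ has only
one non-zero $d_h$.
\end{proposition}

\begin{proof}
We exchange the two legs. Let $\widetilde v$ be the representation
$x\mapsto\Delta(u_x)$, where now the second copy of $M$ is the group algebra and
the first one supplies the coefficients.

Consider the normal form at $a$. As $A_a\not\prec B$, there is a sequence
$k_n\in\Z^2$ along which the coefficients of $v_{k_n}$ in the second leg tend to
$0$. Thus $\rho_h(k_n)\to0$ weakly for every $h$. The genuine representation
$\rho_h\ot\overline{\rho_h}$ therefore has an atomless spectral measure on
$\Z^2$, with respect to the trace. By Lemma \ref{haar}, the image of $\Z^2$
generates $L^\infty(\T^2)$. Every $g\notin\Z^2$ acts freely on this algebra, so
$|\tr\rho_h(g)|^2=0$ for all $g\ne1$. Hence $\rho_h$ is contained in a multiple
of a twisted regular representation. By Fell's absorption principle,
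$\widetilde v$ is regular on $\alpha_a(\Gamma)$. As this holds for all $a$, the
representation $\widetilde v$ has a model, with intertwiner $\xi$.

Suppose first that $p'\xi\ne0$. By \eqref{degenerate},
$\widetilde v\prec\alpha_a(\Gamma)$ for some $a$. Criterion (b), applied to
$\Delta(U_s)=U_s\ot U_s$, gives $LG\prec P=L_\Omega(\alpha_a(\Gamma))$. We have
$P'\cap M=\C$. If $P\prec B\rtimes C_G(s)$, the uniform approximation recalled
above gives $LG\prec B\rtimes C_G(s)$. This is impossible for $s\ne1$, since
$C_G(s)$ has infinite index. By Lemma \ref{coaction}(1), $\Delta(P)$ has trivial
relative commutant in $M\ot LG$. So the projections $d_h$ of the normal form at
$a$ are scalars.

Otherwise $q_\phi\xi\ne0$ for some $\phi$. By Lemmas \ref{support}(1) and
\ref{follow}, the representation $g\mapsto\Delta(u_g)$ of $\Gamma_\phi$ has a
non-zero subrepresentation equivalent to $\rho'(g)\ot u_{\delta(g)}$, where
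$\delta(g)=\alpha_{h'}(\phi g\phi^{-1})$. Compare this with the normal form at
$0$, in which $\vartheta\in\{\id,\iota\}$. For some $h$, we get a non-zero
intertwiner from $\rho'(g)\ot u_{\delta(g)}$ to
$w^h_{\vartheta g}u_{\vartheta g}\ot\rho_h(\vartheta g)$.

This intertwiner is an invariant vector in a tensor product of two projective
representations. One of them is
$\zeta\mapsto\rho_h(\vartheta g)\zeta u_{\delta(g)}^*$ on $d_hL^2M$, which must
therefore have a non-zero finite dimensional subrepresentation. As at the end of
the proof of Lemma \ref{follow}, $\rho_h\circ\vartheta$ then contains
$u_{\delta(g)}\ot\rho''(g)$, with $\rho''$ a non-zero representation in
$B(\ell^2)$. So $\tr d_h\ge\dim\rho''\ge1$, and $d_h=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{case1} and \ref{case2} and Lemma \ref{triangle},
\[
w\Delta(u_x)w^*=u_{\delta(x)}\ot\rho(x)\qquad(x\in\cG),
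\]
where $w\in M\ot LG$ is unitary and $\delta\in\Aut(\cG)$. Let $\Delta_G$ be the
restriction of $\Delta$ to $LG$. Since
$(\Delta\ot\id)\Delta=(\id\ot\Delta_G)\Delta$, the unitary
\[
\Theta=w_{12}\,(\Delta\ot\id)(w)\,(\id\ot\Delta_G)(w)^*
\]
intertwines $u_{\delta(x)}\ot\Delta_G\rho(x)$ with
$u_{\delta^2(x)}\ot\rho(\delta x)\ot\rho(x)$. Considering its coefficients in
the first leg, we see that $\delta^2$ and $\delta$ are conjugate on a subgroup
of finite index. As $\cG$ is ICC, $\delta$ is inner. After changing $w$, we may
assume that $\delta=\id$. Then $\Theta=1\ot\Theta_0$ and
\[
\Theta_0\,\Delta_G(\rho(x))\,\Theta_0^*=\rho(x)\ot\rho(x).
\]

By Lemma \ref{coaction}(2), $\Ad\rho$ is weakly mixing on $LG$. So the tensor
powers of $\rho$ have trivial relative commutants. It follows that
$V=\Theta_0^*$ satisfies
\[
V_{21}\sim V,\qquad
(\Delta_G\ot\id)(V)(V\ot1)\sim(\id\ot\Delta_G)(V)(1\ot V).
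\]
By \cite[Theorem 3.3]{IPV}, every unitary of $LG\ot LG$ with these two
properties equals $\Delta_G(y_0^*)(y_0\ot y_0)$ for a unitary $y_0\in LG$.
Replacing $w$ by $(1\ot y_0)w$, we get $\Theta=1$. Then
$\Delta_G(\rho(x))=\rho(x)\ot\rho(x)$. Hence $\rho(x)=U_{q(x)}$ for a
homomorphism $q\colon\cG\to G$. Put $G_1=q(\cG)$.

The equality $\Theta=1$ says that
$\Ad(\mathrm{diag}(w,1))\circ(\id\ot\Delta)$ is a coaction of $G$ on
$\mathbf M=\mathrm M_2(\C)\ot M$. Let $\mathbf M_s$ be its spectral subspaces,
and put $\mathbf B=\mathbf M_1$. The diagonal corners of $\mathbf M_s$ are
$M^q_s$ and $BU_s$. We have $\mathbf M_se_{22}=\mathbf B(e_{22}\ot U_s)$. So a
central projection of $\mathbf B$ which annihilates $e_{22}$ annihilates
$\mathbf Me_{22}$, and is zero. We can therefore identify the centres of
$\mathbf B$ and $B$. For $c$ in this centre and $m\in\mathbf M_s$, we have
$mc=\sigma_s(c)m$.

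Let $z$ be the central support of $e_{11}$ in $\mathbf B$. The unitaries $u_x$
in the first corner show that $z$ and the functional $c\mapsto\tr(ce_{11})$ are
$G_1$-invariant. If $z\sigma_s(z)\ne0$, then $e_{11}\mathbf M_se_{11}\ne0$, so
$s\in G_1$. Since $M$ is a factor, $G$ is ergodic on the centre of $B$. Thus the
projections $\sigma_s(z)$, $s\in G/G_1$, form a partition of unity. In
particular, $G_1$ has finite index $n$, and it is ergodic on the centre of $Bz$.

By ergodicity, $\tr(ce_{11})=n\tr(cze_{22})$ for all central $c$. So $ze_{22}$
is equivalent in $\mathbf B$ to a subprojection of $e_{11}$. A partial isometry
$e_{12}\ot y$ giving this equivalence has the required properties.
\end{proof}

\section{Examples}\label{examples}

We begin with two observations. First, suppose that $\ker q=\Lambda$ in Theorem
\ref{main}. Then $yU_{q(g)}y^*\in Nu_g$ is a representation of $\Gamma$ with
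support $f\in N$. By Theorem \ref{cocycle}, $f=1$, and hence $z=1$. So $q$
restricts to an isomorphism $\Gamma\to G$, and $\sigma\circ q$ is conjugate to
$\beta$.

Second, let $K$ be a normal subgroup of $\cG$ which is not contained in
$\Lambda$. Then $L_\Omega(K)'\cap M=\C$. Indeed, the image of $K$ in $\Gamma$
contains a lattice of translations, and $K\cap\Lambda$ is infinite. If $x$
centralizes a subgroup of finite index in $K$, its image in $\Gamma$ is a
translation. A non-zero translation fixes no non-zero $\lambda$. This gives
first $x\in\Lambda$ and then $x=1$.

\subsection{Actions of $\Z^2\rtimes\mathrm{SL}(2,\Z)$}

\begin{corollary}\label{superrigid}
If $\Hom(H,\Z)=0$, then every trace preserving action $\sigma$ of $\Gamma$ on a
finite von Neumann algebra $B$ with $B\rtimes_\sigma\Gamma\cong M(H,\mu,\chi)$
is conjugate to $\beta(H,\mu,\chi)$. If $\Hom(H,\Z)\ne0$, then there is an outer
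action of $\Gamma$ on the AFD $\mathrm{II}_1$ factor which has the same crossed
product and is not conjugate to $\beta(H,\mu,\chi)$.
\end{corollary}

\begin{proof}
Suppose that $\Hom(H,\Z)=0$, and take $q\colon\cG\to\Gamma$ from Theorem
\ref{main}. An abelian subgroup of $\Gamma$ which is normalized by a subgroup of
finite index consists of translations. So $q(\Lambda)\subset\Z^2$, and hence
$q(\Lambda)=0$. Similarly $q(\Z^2)\subset\Z^2$.

Suppose that $q|_\Gamma$ is not injective. Its kernel then contains a lattice of
translations, so $q(\Z^2)=0$. Since $G_1$ has trivial centre, $q$ factors
through $S/\{\pm1\}=\Z/2\Z*\Z/3\Z$. Every involution of $\Gamma$ has linear part
$-1$, so $G_1$ has finite image in $S$. This is absurd. Thus $\ker q=\Lambda$,
and $\sigma\circ q$ is conjugate to $\beta$, with $q|_\Gamma\in\Aut(\Gamma)$.

The group $\Aut(\Gamma)$ is generated by $\iota$ and the inner automorphisms.
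Indeed, an automorphism acting trivially on $\Z^2$ is given by a cocycle
$c\colon S\to\Z^2$. The relation $2c(s)=(1-s)c(-1)$ shows that
$c(-1)\in2\Z^2$ and that $c$ is a coboundary. Since $\beta\circ\iota$ is
conjugate to $\beta$, so is $\sigma$.

Now let $\psi\colon H\to\Z$ be a non-zero homomorphism. The formula
\[
q(\lambda,k,s)=\Big(k+\sum_{i\in I}\psi(\lambda(i))\,i,\ s\Big)
\]
defines a retraction of $\cG$ onto $\Gamma$. So $M=B\rtimes\Gamma$ with
$B=L_\Omega(\ker q)$. The group $\ker q$ is metabelian and has infinite image in
$\cG/\Lambda$. Hence $B$ is an irreducible AFD subfactor, and $B\not\prec N$. A
conjugacy with $\beta$ would give an automorphism of $M$ carrying $N$ onto $B$.
This is impossible by Theorem \ref{classification}.
\end{proof}

For example, \cite[Corollary 5.9]{Sa} gives continuously many mutually
non-conjugate twisted Bernoulli shift actions on the AFD $\mathrm{II}_1$ factor
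for which $H$ is a torsion group. Each of them is determined by its crossed
product, and these crossed products are mutually not stably isomorphic.

\subsection{Groups and actions on $L^\infty(X)$}

\begin{corollary}\label{groups}\
\begin{enumerate}
\item Let $G$ be any countable group. Then $M(H,\mu,\chi)\cong LG$ if and only
if $\mu$ is a coboundary, $\chi^2=1$ and $G\cong\Lambda(H)\rtimes\Gamma$.
\item Let an ICC group $G$ act freely on a probability space $Y$, preserving the
measure, with $L^\infty(Y)\rtimes G\cong M(H,1,\chi)$. Then $G\cong\Gamma$, and
the action is conjugate to $\beta(H,1,\chi)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) If $M=LG$, then $G$ is ICC and Theorem \ref{main} applies with $B=\C$. So
$q$ is an isomorphism and $M\cong L(\cG)=M(H,1,1)$. Both implications now follow
from Theorem \ref{classification}.

(2) The algebra $fL_\Omega(\ker q)f$ is maximal abelian in $fMf$. By the second
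observation, $\ker q\subset\Lambda$. Since $N$ is abelian,
$Nf=L_\Omega(\ker q)f$, which forces $\ker q=\Lambda$. The first observation
completes the proof.
\end{proof}

\begin{remark}
The ICC assumption cannot be dropped from Theorem \ref{main}. For $H=\Z/3\Z$,
the automorphism $(-1)_*$ gives an outer action of $\Z/2\Z$ on $M=M(H,1,1)$. So
$M$ is the crossed product of the fixed point subfactor by $\Z/2\Z$. If this
decomposition came from a homomorphism $q$, then $(-1)_*$ would be given by a
character of $\cG$ modulo inner automorphisms, contrary to Corollary \ref{out}.
We do not know whether the ICC assumption is needed in Corollary
\ref{groups}(2), and we make no claim about decompositions by cocycle actions.
\end{remark}

\end{document}
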